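\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\act}{\mathfrak{a}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Weight simplices and the chord conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Arnold's chord conjecture, for all contact forms and all closed Legendrian submanifolds, in the cosphere bundles of homogeneous spaces and biquotients of compact Lie groups, and of flat manifolds. The conjecture also holds on the boundary of any Liouville domain that carries a closed family of contactomorphisms with orbits transverse to the contact structure. The length of the shortest chord is bounded independently of the Legendrian. In the proof we attach weights to the two outputs of a Floer co-product and vary them over a simplex. The co-product is non-trivial at the barycenter and trivial when one weight is small, and in the absence of short chords an action gap makes these two facts incompatible.
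\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $Y$ be a closed manifold with a cooriented contact structure $\xi$, let $\alpha$ be a contact form for $\xi$, and let $\Lambda\subset Y$ be a non-empty closed Legendrian submanifold. A \emph{Reeb chord} of length $T>0$ is a trajectory $[0,T]\to Y$ of the Reeb vector field of $\alpha$ with both endpoints on $\Lambda$. The \emph{chord conjecture}, formulated by Arnold \cite{Arnold} for the standard $3$-sphere, asserts that a chord always exists. We say that $(Y,\xi)$ has the \emph{uniform chord property} if for every $\alpha$ there is $T_\alpha<\infty$ such that every $\Lambda$ has a chord of length at most $T_\alpha$.

Hutchings and Taubes \cite{HT} proved the conjecture in dimension three. In higher dimensions, Mohnke \cite{Mohnke} proved it for boundaries of subcritical Stein domains, and Zhou \cite{Zhou} for boundaries of Liouville domains with vanishing symplectic homology; see also \cite{Cieliebak,Ritter}. Cotangent bundles have non-zero symplectic homology, and for a cosphere bundle $S^*M$ with $\dim M\ge3$ the results we know of restrict the Legendrian. Bro\'ci\'c, Cant, and Shelukhin \cite{BCS} treat conormal lifts of submanifolds. Zhou \cite{Zhou} treats aspherical Legendrians if $T^*M$ has a $k$-semi-dilation, and Legendrians with $\pi_2=0$ if $\pi_2(M)\to H_2(M)$ is non-zero.

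We impose no condition on $\Lambda$ or $\alpha$, and use symmetries of $\xi$ instead. Let $B$ be a closed connected manifold and let $g_b\colon Y\to Y$, $b\in B$, be a smooth family of coorientation preserving contactomorphisms. We call the family \emph{transverse} if, for every $y\in Y$, the map
\[
B\to Y,\qquad b\mapsto g_b(y),
\]
is transverse to $\xi$. In other words, the image of its differential is nowhere contained in $\xi$. The maps $g_b$ need not preserve any contact form. For $B=S^1$ and connected $Y$, a transverse family is a positive loop of contactomorphisms, up to orientation.

\begin{theorem}\label{t:main}
If $(Y,\xi)$ is the boundary of a Liouville domain and admits a transverse family, then it has the uniform chord property.
\end{theorem}

The left translations of a compact Lie group form a transverse family on its cosphere bundle, and the uniform chord property descends along submersions. This leads to our second result.

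\begin{theorem}\label{t:cosphere}
Let $M$ be a closed manifold of positive dimension which is the image of a submersion from a compact connected Lie group. Then $S^*M$ has the uniform chord property. In particular, the chord conjecture holds in $S^*M$ if $M$ is a homogeneous space or a biquotient of a compact connected Lie group, a flat manifold, or a spherical space form.
\end{theorem}

Theorem \ref{t:main} also applies to all Liouville fillable contact manifolds that admit a periodic Reeb flow, for example Brieskorn manifolds. That case only needs $B=S^1$. Our main interest is in families that cannot be replaced by loops. The cosphere bundles of $T^n$ with $n\ge2$, of $S^2\times S^2$, and of $SU(3)$ are covered by Theorem \ref{t:cosphere} and have no positive loops, see Section \ref{S:examples}. We do not prove the chord conjecture for arbitrary contact manifolds.

The proof resembles a construction of Ekholm and Oancea \cite{EO}. Building on a vanishing argument of Seidel \cite{Seidel-biased}, they attach weights to the outputs of a Floer co-product and let the weights range over a simplex. Near the boundary of the simplex one weight is small, which makes the operation trivial, and they extract information from the whole family. In \cite{EO} the weights scale a Hamiltonian term. Here they scale the positions of Lagrangians in the symplectization.

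In outline, suppose that $\Lambda$ has no short chords. Mohnke's construction then gives Lagrangians $L_s\cong\Lambda\times S^1$, at radius about $s$ in the symplectization, which bound no disks of small positive area. For weights $w=(w_1,w_2)$ with $w_1+w_2=1$, we consider
\[
P_w=L_{w_1}\times L_{w_2}\times B
\]
and its image $Q_w$ under a symplectomorphism that applies $g_b$ to the first two factors. The second factor carries the opposite symplectic form. We make three observations about the Floer homology of $(P_w,Q_w)$, taken over a truncated Novikov ring.
\begin{itemize}
\item If one weight is small, transversality of the family makes $P_w$ and $Q_w$ disjoint.
\item At the barycenter there is a class of large torsion order. It is a $B$-family version of the co-product on the Floer homology of $L_{1/2}$.
\item The maximal torsion order depends continuously on $w$, and is always either small or large.
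\end{itemize}
These statements contradict each other. We use ungraded Floer homology with $\Z_2$-coefficients below the area of the smallest disk. Hence no assumption on orientations or Maslov classes is needed, and classical transversality suffices.

Several ingredients have earlier sources. Floer homology below the bubbling threshold is due to Chekanov \cite{Chekanov}, and we use it in the language of torsion exponents of \cite{FOOO}. The Lagrangian $Q_w$ is a version of Weinstein's moment Lagrangian \cite{Weinstein}. Transitive compact groups were used by Guillermou and Vichery \cite{GV} and by Viterbo \cite{Viterbo} to bound spectral norms of exact Lagrangians. Albers, Fuchs, and Merry \cite{AFM} related positive loops to the periods of closed Reeb orbits.

\section{Transverse families, weights, and Lagrangian pairs}\label{S:setup}

In this section we construct the pairs $(P_w,Q_w)$ and establish their elementary properties. We fix a Liouville domain with boundary $Y$, a contact form $\alpha$, and a transverse family $g$. Let $(W,\lambda)$ be the completion of the domain. The Liouville flow identifies the symplectization $SY=(0,\infty)\times Y$ with an open subset of $W$ on which $\lambda=r\alpha$.

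\subsection{The moment form}
Fix a Riemannian metric on $B$ and a point $b_0\in B$. After replacing $g_b$ by $g_b\circ g_{b_0}^{-1}$ we may assume that $g_{b_0}=\id$. Each $g_b$ lifts to a diffeomorphism $\hat g_b$ of $SY$ which preserves $\lambda$ and commutes with scaling in $r$. Define the \emph{moment form} $\mu_b(x)\in T_b^*B$, $x\in SY$, by
\[
\mu_b(x)(v)=\lambda\bigl(\partial_v\hat g_b(x)\bigr),\qquad v\in T_bB.
\]
The pull-back of $\lambda$ under $(b,x)\mapsto\hat g_b(x)$ is then $\lambda+\mu$. The moment form is homogeneous of degree one in $r$, and transversality says that it has no zeros. By compactness there are constants $0<m_0\le m_1$ such that
\begin{equation}\label{eq:moment}
m_0\,r(x)\le|\mu_b(x)|\le m_1\,r(x)
\end{equation}
for all $b$ and $x$. We set
\[
\delta=\frac{m_0}{4m_1},\qquad
\Delta_\delta=\{(w_1,w_2)\colon w_1+w_2=1,\ w_1\ge\delta,\ w_2\ge\delta\},
\]
and call $\Delta_\delta$ the \emph{weight simplex}.

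\subsection{Doubling}
Consider the exact symplectic manifold
\[
X=W\times W\times T^*B,\qquad \lambda_X=\lambda\oplus(-\lambda)\oplus p\,db,\qquad \omega=d\lambda_X,
\]
and its open subset $X_+=SY\times SY\times T^*B$. Define a diffeomorphism of $X_+$ by
\begin{equation}\label{eq:Psi}
\Psi(x,y,b,p)=\bigl(\hat g_b(x),\ \hat g_b(y),\ b,\ p-\mu_b(x)+\mu_b(y)\bigr).
\end{equation}
In $\Psi^*\lambda_X$ the first two factors contribute the extra term $\mu_b(x)-\mu_b(y)$, and the third factor contributes its negative. Thus
\begin{equation}\label{eq:exact}
\Psi^*\lambda_X=\lambda_X.
\end{equation}
This identity holds for any smooth family, transverse or not. We do not assume that $\Psi$ extends to $X$.

For a compactly supported Hamiltonian $H$ on $X$ we write
\[
\|H\|=\int_0^1(\max H_t-\min H_t)\,dt.
\]

\subsection{Weighted Lagrangians}\label{s:weighted}
Let $A>0$. A Lagrangian $P\subset X$ is \emph{$A$-exact} if there is a function $k\colon P\to\R/A\Z$, called a \emph{primitive}, with $dk=\lambda_X|_P$. Given two such Lagrangians with primitives $(P_0,k_0)$ and $(P_1,k_1)$, the \emph{action} of $z\in P_0\cap P_1$ is
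\[
\act(z)=k_0(z)-k_1(z)\in\R/A\Z.
\]
Compactly supported Hamiltonian isotopies preserve $A$-exactness and carry primitives along. Suppose that $P_0$ and $P_1$ are properly embedded with compact intersection. Then, after a sufficiently small such isotopy, each action is as close as we wish to an action of the original pair.

From here until the end of Section \ref{S:barycenter} we make the following assumption:
\begin{equation}\label{eq:nochords}
\text{$\Lambda$ is connected and has no Reeb chord of length at most $2A/\delta$.}
\end{equation}
Write $\phi^t$ for the Reeb flow. By \eqref{eq:nochords}, the map
\[
\Lambda\times(0,\infty)\times[0,2A/\delta]\to SY,\qquad (z,r,t)\mapsto(r,\phi^t(z)),
\]
is an embedding. It pulls $\lambda$ back to $r\,dt$. Following \cite{Mohnke}, pick an embedded circle $\theta\mapsto(r(\theta),t(\theta))$ in $(1,2)\times(0,2A)$ that encloses area $A$. For $s\in[\delta,1]$, let $L_s$ be the image of
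\[
j_s\colon\Lambda\times S^1\to SY,\qquad
j_s(z,\theta)=\bigl(s\,r(\theta),\ \phi^{t(\theta)/s}(z)\bigr).
\]
Then $L_s$ is a closed embedded Lagrangian in $\{s<r<2s\}$. The form $j_s^*\lambda=r(\theta)\,dt(\theta)$ is independent of $s$, and its periods lie in $A\Z$.

For $w\in\Delta_\delta$ define
\[
P_w=L_{w_1}\times L_{w_2}\times0_B,\qquad Q_w=\Psi(P_w),
\]
where $0_B\subset T^*B$ is the zero section. These Lagrangians are closed and $A$-exact.

\begin{lemma}\label{l:boundary}
The families $P_w$ and $Q_w$ are induced by compactly supported Hamiltonian isotopies of $X$. If $w\in\partial\Delta_\delta$, then $P_w\cap Q_w=\varnothing$.
\end{lemma}

\begin{proof}
In the parameterizations given by $j_s$ and $\Psi$, the pull-back of $\lambda_X$ is independent of $w$, by \eqref{eq:exact}. Both families are therefore exact isotopies of closed embedded Lagrangians. This gives the first statement.

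By \eqref{eq:Psi}, an intersection point requires $\mu_b(x)=\mu_b(y)$ for some $b\in B$, $x\in L_{w_1}$, and $y\in L_{w_2}$. If $w_1=\delta$, then $w_2\ge\frac34$, and \eqref{eq:moment} gives
\[
|\mu_b(x)|<2m_1\delta=\tfrac12m_0<m_0w_2<|\mu_b(y)|.
\]
The case $w_2=\delta$ is symmetric.
\end{proof}

\subsection{An action bound}
The actions of the pair $(P_w,Q_w)$ may be spread over all of $\R/A\Z$. The next lemma concentrates them near zero, at a cost that does not grow with $A$.

\begin{lemma}\label{l:action}
There is a constant $C>0$, independent of $\Lambda$, $A$, and $w$, with the following property. There are compactly supported Hamiltonians $H'$ and $H''$ with $\|H'\|,\|H''\|\le C$ whose time one maps take $P_w$ and $Q_w$ to Lagrangians $P'$ and $Q'$, respectively, such that for suitable primitives all actions of $(P',Q')$ lie in $[-C,C]$ modulo $A$.
\end{lemma}

\begin{proof}
Let $U\subset B$ be a small open ball around $b_0$. Choose a smooth homotopy $\rho_t\colon B\to B$ with $\rho_0=\id$ and $\rho_1(U)=\{b_0\}$. Let $\kappa$ be an upper bound for $|\partial_t\rho_t|$ and $|d\rho_1|$. Since $B$ is connected, it has a Morse function $f$ with all critical points in $U$. After multiplying $f$ by a constant we have
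\begin{equation}\label{eq:df}
|df|>4m_1\kappa\quad\text{on }B\setminus U.
\end{equation}
Set $C=\max(2\max|f|,\ 8m_1\kappa+2)$.

Let $P'=L_{w_1}\times L_{w_2}\times\operatorname{graph}(df)$. It is obtained from $P_w$ by the flow of a cut-off of the Hamiltonian $\pm f(b)$, which has norm at most $C$.

Let $\Psi_t$ be the map \eqref{eq:Psi} for the family $b\mapsto g_{\rho_t(b)}$, and let $Q'=\Psi_1(P_w)$. By \eqref{eq:exact}, the vector field $V_t$ of the isotopy $\Psi_t$ is Hamiltonian, with Hamiltonian $\lambda_X(V_t)$ up to sign. At the point $\Psi_t(x,y,b,p)$ this function equals
\[
\bigl(\mu_{\rho_t(b)}(x)-\mu_{\rho_t(b)}(y)\bigr)\bigl(\partial_t\rho_t(b)\bigr).
\]
Since $r<2$ on every $L_s$, its absolute value on $\Psi_t(P_w)$ is at most $4m_1\kappa$. Cutting it off outside a small neighborhood of $\Psi_t(P_w)$ gives a Hamiltonian on $X$ of norm at most $C$ that takes $Q_w$ to $Q'$.

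The moment form of the family $b\mapsto g_{\rho_1(b)}$ is $\mu_{\rho_1(b)}\circ d\rho_1$. Hence $|p|\le4m_1\kappa$ on $Q'$, and by \eqref{eq:df} all points of $P'\cap Q'$ lie over $U$. Over $U$ the map $\Psi_1$ is the identity. Let $k(x,y)$ be a primitive on $P_w$. We use the primitives $k+f$ on $P'$ and $k\circ\Psi_1^{-1}$ on $Q'$. An intersection point over $b\in U$ then has action $f(b)\in[-C,C]$.
\end{proof}

\section{Floer homology below the bubbling threshold}\label{S:floer}

In this section we recall the Floer theory that we need, and then study pairs whose actions are concentrated near zero. We write
\[
E=A/2,
\]
and let $R$ be the ring of finite sums $\sum q^{e_i}$ with $\Z_2$-coefficients and real exponents $e_i\ge0$, modulo the relations $q^e=0$ for $e\ge E$.

\subsection{Complexes, products, and torsion}
In addition to closed $A$-exact Lagrangians we use two non-compact ones. With $L=L_{1/2}$ and $\Delta_W\subset W\times W$ the diagonal, they are
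\begin{equation}\label{eq:KD}
K=L\times L\times T^*_{b_0}B,\qquad D=\Delta_W\times0_B.
\end{equation}
Both are $A$-exact, and $K\cap D$ is compact. We also allow compactly supported Hamiltonian perturbations of them. Each of $K$ and $D$ occurs at most once in any collection of Lagrangians below, so all pairwise intersections are compact.

Fix a compatible almost complex structure $J_0=J\oplus(-J)\oplus J_B$ on $X$, where $J$ and $J_B$ are conical at infinity. We count holomorphic polygons for generic domain dependent perturbations of $J_0$ with compact support in $X$. Consider a polygon $u$ with consecutive boundary arcs on $P_0,\dots,P_m$, inputs $z_i\in P_{i-1}\cap P_i$, and output $z_0\in P_0\cap P_m$. Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\int u^*\omega\equiv\act(z_1)+\dots+\act(z_m)-\act(z_0)\pmod A.
\end{equation}

For a transverse pair, let $CF(P_0,P_1)$ be the free $R$-module on $P_0\cap P_1$. Its differential $d$ counts rigid strips $u$ with coefficient $q^{\int u^*\omega}$. Rigid triangles, counted in the same way, define a product
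\[
CF(P_0,P_1)\otimes CF(P_1,P_2)\to CF(P_0,P_2).
\]
The following facts are standard; see \cite{Chekanov,FOOO} for the truncation and for (c), and \cite{Seidel-book} for products.

\begin{proposition}\label{p:floer}
For Lagrangians as above in general position, the following hold.
\begin{itemize}
\item[(a)] We have $d^2=0$. The homology $HF(P_0,P_1)$ is independent of the almost complex structure.
\item[(b)] The product is a chain map and is associative on homology.
\item[(c)] Let $P_0$ and $P_1$ be closed, and let $\varphi$ be the time one map of a compactly supported Hamiltonian $H$. Then there are $R$-linear maps in both directions between $HF(P_0,P_1)$ and $HF(P_0,\varphi P_1)$ whose two compositions are multiplication by $q^{\|H\|}$.
\end{itemize}
\end{proposition}

We recall why the proofs from the exact case apply. Only curves of area less than $E$ contribute to identities over $R$. Such curves remain in a compact set by the monotonicity lemma \cite{Sikorav}, since $X$, $K$, and $D$ are geometrically bounded. There are no sphere bubbles since $X$ is exact. There are no disk bubbles since a non-constant holomorphic disk on an $A$-exact Lagrangian has area at least $A$. In (c), a continuation solution is counted with coefficient $q^e$, where $e$ is its topological energy plus the upper bound for the curvature term. Then $e$ dominates the geometric energy, so solutions with $e<E$ do not bubble. The curvature bounds for the two directions add up to $\|H\|$.

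For a transverse pair of closed $A$-exact Lagrangians, define the \emph{torsion order}
\[
\tau(P_0,P_1)=\inf\{s\ge0\colon q^s\,HF(P_0,P_1)=0\}\in[0,E].
\]
It does not depend on primitives, and it vanishes for disjoint pairs. By (c), moving $P_1$ by the flow of $H$ changes $\tau$ by at most $\|H\|$. The same holds for $P_0$, as one sees by applying the inverse flow to both Lagrangians. Consequently $\tau$ extends by continuity to non-transverse pairs, and
\begin{equation}\label{eq:lipschitz}
|\tau(\varphi'P_0,\varphi''P_1)-\tau(P_0,P_1)|\le\|H'\|+\|H''\|
\end{equation}
whenever $\varphi'$ and $\varphi''$ are the time one maps of $H'$ and $H''$.

\subsection{Pairs with small actions}
Let $0<3\eta<E$. A transverse pair with primitives is \emph{$\eta$-small} if all its actions lie in $[-\eta,\eta]$ modulo $A$. We then regard the actions as real numbers in this interval.

Consider a strip or triangle of area less than $E$ whose corners all belong to $\eta$-small pairs. The two sides of \eqref{eq:stokes} differ by less than $2E=A$, so they are equal as real numbers. In particular, for an $\eta$-small pair,
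\[
dx=\sum_y n_{xy}\,q^{\act(x)-\act(y)}\,y,\qquad n_{xy}\in\Z_2,
\]
where $n_{xy}=0$ unless $\act(x)>\act(y)$.

Let $cf(P_0,P_1)$ be the $\Z_2$-vector space on $P_0\cap P_1$, with $\partial x=\sum_y n_{xy}y$. All terms in a given matrix entry of $d^2$ have the same exponent, which is less than $E$. Hence $\partial^2=0$, and we denote the homology by $hf(P_0,P_1)$. For the same reason, if the three pairs formed from $P_0,P_1,P_2$ are $\eta$-small, then triangles of area less than $E$ define a product on $hf$.

\begin{lemma}\label{l:small}
For an $\eta$-small pair the following hold.
\begin{itemize}
\item[(a)] If $hf=0$, then $q^{2\eta}HF=0$.
\item[(b)] There is a $\Z_2$-linear map $\iota\colon hf\to HF$ such that $q^s\iota(c)\ne0$ whenever $c\neq0$ and $0\le s<E-2\eta$.
\item[(c)] If all three pairs in a product are $\eta$-small, then $\iota(c)\cdot\iota(c')=q^\eta\,\iota(c\cdot c')$.
\end{itemize}
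\end{lemma}

\begin{proof}
For (a), choose $h=(h_{xy})$ with $\partial h+h\partial=\id$, and set
\[
\tilde hx=\sum_yh_{xy}\,q^{2\eta+\act(x)-\act(y)}\,y.
\]
The exponents are non-negative, and $d\tilde h+\tilde hd=q^{2\eta}\id$.

For (b), the formula $\iota(x)=q^{\eta-\act(x)}x$ defines a chain map $cf\to CF$. Given a non-zero class $c$, choose a linear functional $\ell$ on $cf$ that vanishes on boundaries and takes the value $1$ on $c$. The $R$-linear functional $\tilde\ell(x)=\ell(x)q^{\eta+\act(x)}$ on $CF$ satisfies
\[
\tilde\ell(dx)=q^{\eta+\act(x)}\ell(\partial x)=0,\qquad \tilde\ell(q^s\iota(c))=q^{s+2\eta}.
\]
The last expression is non-zero for $s<E-2\eta$.

For (c), a triangle with inputs $x,y$ and output $z$ has area $\act(x)+\act(y)-\act(z)$. It therefore contributes $q^{2\eta-\act(z)}z=q^\eta\iota(z)$ to $\iota(x)\cdot\iota(y)$.
\end{proof}

Parts (a) and (b) show that an $\eta$-small pair of closed Lagrangians has $\tau\le2\eta$ or $\tau\ge E-2\eta$. Together with Lemma \ref{l:action}, this gives a gap that is uniform over the weight simplex.

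\begin{corollary}\label{c:gap}
Let $C$ be as in Lemma \ref{l:action} and suppose that $E=10(C+1)$. Then $\tau(P_w,Q_w)\ne E/2$ for all $w\in\Delta_\delta$.
\end{corollary}

\begin{proof}
Perturb the pair $(P',Q')$ of Lemma \ref{l:action} to a transverse pair that is $(C+1)$-small, using a Hamiltonian of norm at most $1$. Its torsion order is at most $2C+2$ or at least $E-2C-2$. By \eqref{eq:lipschitz}, it differs from $\tau(P_w,Q_w)$ by at most $2C+1$. Thus $\tau(P_w,Q_w)$ is at most $4C+3$ or at least $6C+7$, whereas $E/2=5C+5$.
\end{proof}

\section{The co-product at the barycenter}\label{S:barycenter}

In this section we take $w=(\frac12,\frac12)$ and write $P=L\times L\times0_B$ and $Q=\Psi(P)$. We prove the following.

\begin{proposition}\label{p:barycenter}
At the barycenter, $\tau(P,Q)=E$.
\end{proposition}

The class of large torsion order comes from the operation
\begin{equation}\label{eq:coproduct}
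HF(P,D)\otimes HF(D,Q)\to HF(P,Q).
\end{equation}
If $B$ is a point, a triangle contributing to \eqref{eq:coproduct} unfolds along $\Delta_W$ to a disk in $W$ with boundary on $L$ and with two outputs, one for each factor of $L\times L$. In this sense \eqref{eq:coproduct} is a co-product on the Floer homology of $L$, parameterized by $B$. We detect it by restricting to the fiber over $b_0$, that is, by multiplying with a class in $HF(K,P)$.

\subsection{Intersections and actions}
Let $k_L\colon L\to\R/A\Z$ be a primitive of $\lambda|_L$. We use the primitive $k_L(x)-k_L(y)$ on $P$ and on $K$, and the primitive $0$ on $D$. On $Q$ we use the push-forward under $\Psi$ of the primitive on $P$.

\begin{lemma}\label{l:zero}
The map $\Psi$ preserves $K$ and $D\cap X_+$, together with their primitives. We have $K\cap D\subset P\cap Q$. All actions of the five pairs
\[
(K,P),\quad(P,D),\quad(K,D),\quad(D,Q),\quad(K,Q)
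\]
are zero.
\end{lemma}

\begin{proof}
Since $g_{b_0}=\id$, the restriction of $\Psi$ to $K$ changes only the coordinate $p$. On $D$ we have $x=y$, so the two moment terms in \eqref{eq:Psi} cancel. This proves the first statement. The set $K\cap D$ consists of the points $(x,x,b_0,0)$ with $x\in L$. These lie in $P$ and are fixed by $\Psi$. The actions of the first three pairs vanish by our choice of primitives. The intersections of the last two pairs, with their actions, are the images under $\Psi$ of those of $(D,P)$ and $(K,P)$.
\end{proof}

The pair $(P,Q)$ does not appear in this list, and we make no claim about its actions.

\subsection{A local model}
Write $Z'$ and $Z''$ for the zero sections of $T^*(L\times L)$ and $T^*B$. Let $D'\subset T^*(L\times L)$ be the conormal bundle of the diagonal, and let $F=T^*_{b_0}B$. In $T^*(L\times L)\times T^*B$ consider the exact Lagrangians
\[
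Z=Z'\times Z'',\qquad K_0=Z'\times F,\qquad D_0=D'\times Z''.
\]
We write $hf$ also for their ordinary Floer homology over $\Z_2$. With the zero primitives all actions vanish, so after a small perturbation all strips and triangles have small area.

\begin{lemma}\label{l:model}
The product $hf(K_0,Z)\otimes hf(Z,D_0)\to hf(K_0,D_0)$ is surjective. The product $hf(K_0,D_0)\otimes hf(D_0,Z)\to hf(K_0,Z)$ is non-zero.
\end{lemma}

\begin{proof}
We compute with split Floer data. In both products the factor $T^*B$ contributes the map
\[
hf(F,Z'')\otimes hf(Z'',Z'')\to hf(F,Z'')=\Z_2,
\]
which is surjective because $hf(Z'',Z'')$ has a unit. In the first product the other factor contributes
\[
hf(Z',Z')\otimes hf(Z',D')\to hf(Z',D'),
\]
which is surjective for the same reason. In the second product it contributes
\begin{equation}\label{eq:duality}
hf(Z',D')\otimes hf(D',Z')\to hf(Z',Z')\cong H^*(L\times L;\Z_2).
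\end{equation}
By Poincar\'e duality in Floer theory \cite{Seidel-book}, the composition of \eqref{eq:duality} with evaluation on the fundamental class of $L\times L$ is a perfect pairing. The exact Lagrangians $Z'$ and $D'$ intersect cleanly in a copy of $L$, with constant action, so $hf(Z',D')\cong H^*(L;\Z_2)\ne0$ by \cite{Pozniak}. Hence \eqref{eq:duality} is non-zero.
\end{proof}

We now transfer this computation to $X$. Move $K$, $P$, $D$, and $Q$ into general position by $C^\infty$-small compactly supported Hamiltonian isotopies, and keep the same notation for the perturbed Lagrangians. By Lemma \ref{l:zero}, for any given $\eta>0$ the five pairs listed there are $\eta$-small once the perturbations are small enough.

\begin{lemma}\label{l:local}
If $\eta$ and the perturbations are sufficiently small, then the product
\[
hf(K,P)\otimes hf(P,D)\to hf(K,D)
\]
is surjective, and the product
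\[
hf(K,D)\otimes hf(D,Q)\to hf(K,Q)
\]
is non-zero.
\end{lemma}

\begin{proof}
We first describe charts for the unperturbed Lagrangians. Take a Weinstein neighborhood of $L$ in $SY$ and use it in both $W$-factors, reversing the sign of covectors in the second. This gives a symplectomorphism from a neighborhood of $P$ in $X_+$ to a neighborhood of $Z$. It takes $P$ to $Z$, and the parts of $K$ and $D$ in the neighborhood to the corresponding parts of $K_0$ and $D_0$. By Lemma \ref{l:zero}, its composition with $\Psi^{-1}$ is a chart around $Q$ with the same properties, with $Q$ in place of $P$.

Let $S$ denote either $P$ or $Q$. Choose neighborhoods $\mathcal U'\Subset\mathcal U$ of $S$ whose closures are compact and lie in the chart. Since $K\cap D\subset S$, all intersections among $K$, $D$, and $S$ lie in $S$. The compact set $\overline{\mathcal U}\setminus\mathcal U'$ misses $S$, and its intersections with $K$ and $D$ are disjoint. After a small perturbation, all intersections among the three Lagrangians lie in $\mathcal U'$ and the last two properties persist.

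For the strips and triangles on these three Lagrangians, we perturb $J_0$ only in small neighborhoods of their intersection points. This suffices for transversality, since every such curve has an end in one of these neighborhoods \cite{FHS}. We choose the neighborhoods inside $\mathcal U'$, so that the curves are $J_0$-holomorphic outside $\mathcal U'$.

A curve that leaves $\mathcal U$ passes through the center of a ball of fixed radius which lies in $\mathcal U\setminus\mathcal U'$ and meets at most one of the Lagrangians. By the monotonicity lemma \cite{Sikorav}, its area is at least some $\hbar>0$, independent of the perturbations provided they are small. On the other hand, the curves that define the complexes $cf$ and their product have area at most $3\eta$. If $3\eta<\hbar$, they all lie in $\mathcal U$.

Use the chart to transport the perturbed Lagrangians and the almost complex structures on $\overline{\mathcal U}$ to the model, and extend them there. The perturbing Hamiltonians can be extended by a cut-off. For small perturbations all strips and triangles in the model have area less than $\hbar$, so by the same estimate they lie in the image of $\mathcal U$. The complexes and products in $X$ and in the model therefore coincide. Lemma \ref{l:model} gives the first assertion for $S=P$ and the second for $S=Q$.
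\end{proof}

\begin{proof}[Proof of Proposition \ref{p:barycenter}]
By Lemma \ref{l:local}, there are classes $e\in hf(K,P)$, $a\in hf(P,D)$, and $a'\in hf(D,Q)$ with $(e\cdot a)\cdot a'\ne0$ in $hf(K,Q)$. Let
\[
c=\iota(a)\cdot\iota(a')\in HF(P,Q).
\]
Associativity and Lemma \ref{l:small}(c) give
\[
\iota(e)\cdot c=\bigl(\iota(e)\cdot\iota(a)\bigr)\cdot\iota(a')=q^{2\eta}\,\iota\bigl((e\cdot a)\cdot a'\bigr).
\]
Lemma \ref{l:small}(b), applied to $(K,Q)$, shows that $q^sc\ne0$ for $s<E-4\eta$. The perturbed pair $(P,Q)$ thus has torsion order at least $E-4\eta$. Letting $\eta$ and the perturbations tend to zero and using \eqref{eq:lipschitz}, we get $\tau(P,Q)=E$ for the unperturbed pair.
\end{proof}

\section{Existence of chords}\label{S:proofs}

In this section we prove the two main theorems.

\subsection{Varying the weights}

\begin{proof}[Proof of Theorem \ref{t:main}]
Given $\alpha$, let $\delta$ and $C$ be the constants of Section \ref{S:setup}. Neither depends on $\Lambda$ or $A$. Set
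\[
A=20(C+1),\qquad T_\alpha=2A/\delta.
\]
Suppose that some closed Legendrian has no chord of length at most $T_\alpha$. Then any of its components satisfies \eqref{eq:nochords}, and we can form the pairs $(P_w,Q_w)$.

By Lemma \ref{l:boundary} and \eqref{eq:lipschitz}, the function $w\mapsto\tau(P_w,Q_w)$ is continuous on $\Delta_\delta$ and vanishes on $\partial\Delta_\delta$. By Proposition \ref{p:barycenter}, it equals $E=10(C+1)$ at the barycenter. It therefore takes the value $E/2$, which contradicts Corollary \ref{c:gap}.
\end{proof}

\subsection{Cosphere bundles}

\begin{lemma}\label{l:descent}
Let $\pi\colon N\to M$ be a surjective submersion of closed manifolds of positive dimension. If $S^*N$ has the uniform chord property, then so does $S^*M$.
\end{lemma}

\begin{proof}
A contact form $\alpha$ on $S^*M$ corresponds to a positive function $H$ on $T^*M\setminus0$ that is homogeneous of degree one. The form is the restriction of the Liouville form to $\{H=1\}$, and its Reeb flow is the Hamiltonian flow of $H$.

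Let $\Sigma\subset T^*N\setminus0$ be the set of non-zero covectors that vanish on the fibers of $\pi$. The natural map $\rho\colon\Sigma\to T^*M\setminus0$ is a submersion with compact fibers, and it pulls the Liouville form back to the restriction of the Liouville form. It follows that $\Sigma$ is coisotropic with characteristic distribution $\ker d\rho$.

Extend $H\circ\rho$ to a positive homogeneous function $\tilde H$ on $T^*N\setminus0$. This defines a contact form $\tilde\alpha$ on $S^*N$. Since $d\tilde H$ vanishes on $\ker d\rho$, the Hamiltonian vector field of $\tilde H$ is tangent to $\Sigma$, and $\rho$ maps it to that of $H$.

If $\Lambda\subset\{H=1\}$ is a closed Legendrian, then $\rho^{-1}(\Lambda)\subset\{\tilde H=1\}$ is closed and isotropic of dimension $\dim N-1$, hence Legendrian. Its chords project to chords of $\Lambda$ of the same length. We may thus take $T_\alpha=T_{\tilde\alpha}$.
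\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cosphere}]
Let $G\to M$ be a surjective submersion from a compact connected Lie group. The contact manifold $S^*G$ bounds the disk cotangent bundle of $G$. Take $B=G$, and let $g_b$ be the lift to $S^*G$ of left translation by $b$. Let $y$ be a covector at $h\in G$. For $v\in T_bG$, the value of the Liouville form on $\partial_vg_b(y)$ is the pairing of the non-zero covector $g_b(y)$ with the right translate of $v$ by $h$. These translates span $T_{bh}G$, so the family is transverse. Now apply Theorem \ref{t:main} and Lemma \ref{l:descent}.

Homogeneous spaces and biquotients of $G$ are by definition quotients of $G$ by free actions of compact groups. A closed connected flat manifold is covered by a torus, by Bieberbach's theorem. A spherical space form is covered by a sphere, which is homogeneous. In each case we obtain the required submersion.
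\end{proof}

\section{Examples and further developments}\label{S:examples}

In this section we describe further examples and discuss the scope of the method.

\subsection{Compact group actions}
Suppose that a compact connected Lie group $G$ acts on $(Y,\xi)$. The action is a transverse family with $B=G$ exactly when no orbit is tangent to $\xi$, that is, when the contact moment map has no zeros.

\begin{corollary}\label{c:actions}
A Liouville fillable contact manifold has the uniform chord property if it admits an action of a compact connected Lie group with nowhere vanishing moment map. This applies in particular if some contact form has a periodic Reeb flow.
\end{corollary}

The action need not extend to the filling, and the conclusion holds for all contact forms, invariant or not. Examples with a periodic Reeb flow include the links of isolated weighted homogeneous hypersurface singularities, which are filled by their Milnor fibers. Among them are all Brieskorn manifolds, and hence Ustilovsky's exotic contact spheres \cite{Ustilovsky}.

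\subsection{Families and loops}
Frauenfelder, Labrousse, and Schlenk \cite{FLS} show that if $\dim M\ge2$ and a fiber of $S^*M$ lies in a positive loop of Legendrians, then $\pi_1(M)$ is finite and the integral cohomology ring of the universal cover of $M$ is generated by one element. A positive loop of contactomorphisms produces such a loop of Legendrians. Hence the cosphere bundles of tori and other flat manifolds of dimension at least two, of $S^2\times S^2$, and of $SU(3)$ have no positive loops. For them, parameter spaces $B$ of dimension greater than one are essential.

\begin{remark}
The reason for using two copies of $L$ can be described informally as follows. The analogous pair in $W\times T^*B$, built from one copy, is already disjoint. Its Floer homology should be the homology of $B$ with coefficients in the Floer homology of $L$, twisted by the family. Twisted homology can vanish, so there is no contradiction yet. The second copy supplies the dual coefficients, and the co-product then gives a non-zero class. The weights allow us to recover disjointness while keeping this class.
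\end{remark}

\subsection{Further developments}
We used the filling in an essential way only to obtain a geometrically bounded exact manifold that contains the whole symplectization. Every prequantization bundle has a periodic Reeb flow, but in general only non-exact fillings are available, and these may contain holomorphic spheres of small area.

\begin{question}
Does every closed contact manifold with a transverse family have the uniform chord property?
\end{question}

Theorem \ref{t:cosphere} leaves open the cosphere bundles of, for example, hyperbolic manifolds of dimension at least three. These are not images of submersions from compact Lie groups, and our argument gives no information about them.

\begin{thebibliography}{99}

\bibitem{AFM} P.~Albers, U.~Fuchs, and W.~J. Merry, \emph{Positive loops and $L^\infty$-contact systolic inequalities}, Selecta Math. (N.S.) \textbf{23} (2017).

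\bibitem{Arnold} V.~I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), 1--21.

\bibitem{BCS} F.~Bro\'ci\'c, D.~Cant, and E.~Shelukhin, \emph{The chord conjecture for conormal bundles}, preprint, 2024.

\bibitem{Chekanov} Yu.~V. Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. \textbf{95} (1998), 213--226.

\bibitem{Cieliebak} K.~Cieliebak, \emph{Handle attaching in symplectic homology and the chord conjecture}, J. Eur. Math. Soc. \textbf{4} (2002), 115--142.

\bibitem{EO} T.~Ekholm and A.~Oancea, \emph{Symplectic and contact differential graded algebras}, Geom. Topol. \textbf{21} (2017), 2161--2230.

\bibitem{FHS} A.~Floer, H.~Hofer, and D.~Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. \textbf{80} (1995), 251--292.

\bibitem{FLS} U.~Frauenfelder, C.~Labrousse, and F.~Schlenk, \emph{Slow volume growth for Reeb flows on spherizations and contact Bott--Samelson theorems}, J. Topol. Anal. \textbf{7} (2015), 407--451.

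\bibitem{FOOO} K.~Fukaya, Y.-G. Oh, H.~Ohta, and K.~Ono, \emph{Displacement of polydisks and Lagrangian Floer theory}, J. Symplectic Geom. \textbf{11} (2013), 231--268.

\bibitem{GV} S.~Guillermou and N.~Vichery, \emph{Viterbo's spectral bound conjecture for homogeneous spaces}, preprint, 2022.

\bibitem{HT} M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions I, II}, Math. Res. Lett. \textbf{18} (2011), 295--313; Geom. Topol. \textbf{17} (2013), 2601--2688.

\bibitem{Mohnke} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. (2) \textbf{154} (2001), 219--222.

\bibitem{Pozniak} M.~Po\'zniak, \emph{Floer homology, Novikov rings and clean intersections}, Northern California Symplectic Geometry Seminar, Amer. Math. Soc. Transl. Ser. 2, vol.~196, 1999, 119--181.

\bibitem{Ritter} A.~F. Ritter, \emph{Topological quantum field theory structure on symplectic cohomology}, J. Topol. \textbf{6} (2013), 391--489.

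\bibitem{Seidel-biased} P.~Seidel, \emph{A biased view of symplectic cohomology}, Current Developments in Mathematics 2006, International Press, 2008, 211--253.

\bibitem{Seidel-book} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Sikorav} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, Holomorphic curves in symplectic geometry, Progr. Math., vol.~117, Birkh\"auser, 1994, 165--189.

\bibitem{Ustilovsky} I.~Ustilovsky, \emph{Infinitely many contact structures on $S^{4m+1}$}, Internat. Math. Res. Notices (1999), 781--791.

\bibitem{Viterbo} C.~Viterbo, \emph{Inverse reduction inequalities for spectral numbers and applications}, preprint, 2022.

\bibitem{Weinstein} A.~Weinstein, \emph{Symplectic geometry}, Bull. Amer. Math. Soc. (N.S.) \textbf{5} (1981), 1--13.

\bibitem{Zhou} Z.~Zhou, \emph{On the minimal symplectic area of Lagrangians}, J. Symplectic Geom. \textbf{20} (2022).

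\end{thebibliography}

\end{document}
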